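\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,enumerate,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\bR}{\mathbb R}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GF}{GF}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\ev}{\mathbf{E}}
\newcommand{\hmu}{\widehat{\mu}}

\begin{document}
\sloppy
\allowdisplaybreaks
\title[The decoding complexity of good codes]{The maximum-likelihood decoding complexity of asymptotically good codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cycle codes of graphs have a polynomial-time maximum-likelihood decoder, but they are not asymptotically good. We show that, under the nonuniform exponential time hypothesis, no family of binary linear codes has both properties. For \emph{every} such code of length $n$ whose rate and relative distance are bounded away from zero, finding a nearest codeword to a word with errors and erasures requires circuits of size $2^{(\log n)^{2-o(1)}}$, even if a constant-factor approximation is accepted. We also show, unconditionally, that every linear programming description of the convex hull of the code has $n^{\Omega(\log n)}$ inequalities. Both results come from a theorem on minors: puncturing and shortening such a code produces every binary linear code of length at most $n^{1/20}$ and dimension at most $(\log_2 n)^2/600$.
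\end{abstract}

\maketitle

\section{Introduction}

For $\delta \in (0,1)$, we call a binary linear code of length $n$ \emph{$\delta$-good} if its dimension and its minimum distance are both at least $\delta n$. A class of codes is \emph{asymptotically good} if, for some $\delta$, it contains arbitrarily long $\delta$-good codes. We study maximum-likelihood decoding (ML-decoding) of a code $C$ over a symmetric channel that may flip or erase each bit. The received word is some $z \in \{0,1,*\}^n$, and distances from $z$ are measured on the unerased coordinates. For $\alpha \ge 1$, an \emph{$\alpha$-decoder} for $C$ is a Boolean circuit that, given any such $z$, returns a codeword $c \in C$ with
\[\dist(z,c) \le \alpha \dist(z,C).\]
Thus a $1$-decoder performs ML-decoding. The circuit may depend on $C$ in any way, so unlimited preprocessing of the code is allowed.

Our main result says that no good code has a small decoder. It assumes the nonuniform exponential time hypothesis (Hypothesis~\ref{eth}), which asserts that $3$-SAT requires circuits of exponential size. All logarithms are to base $2$.

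\begin{theorem}\label{mainintro}
Assume Hypothesis~\ref{eth}, and let $\delta,\eta \in (0,1)$ and $\alpha \ge 1$. If $n$ is sufficiently large, then every $\alpha$-decoder for every $\delta$-good binary linear code of length $n$ has size at least $2^{(\log n)^{2-\eta}}$.
\end{theorem}

Nelson and van Zwam [\ref{nvz16}] give the existence of an efficient ML-decoder [\ref{nh81}] as a main reason for studying the threshold of cycle codes. At any fixed positive rate, however, these codes have only logarithmic distance. Kashyap [\ref{kashyap}] used matroid decomposition to obtain larger classes with efficient ML-decoders, and proved that these are not asymptotically good either. Theorem~\ref{mainintro} shows that every other binary linear construction must fall short in the same way.

ML-decoding was known to be hard when the code is part of the input [\ref{bmt78}], for specially built codes even after preprocessing [\ref{bn90}, \ref{fm04}], and for particular families such as Reed--Solomon codes over large fields [\ref{gv05}]. In these results the reduction gets to choose the code. There are also lower bounds that hold for all good codes but concern one method of decoding, such as those of Lafourcade and Vardy [\ref{lv95}] for trellises and of Etzion, Trachtenberg and Vardy [\ref{etv99}] for cycle-free Tanner graphs. We know of no earlier superpolynomial bound that applies both to all good codes and to all algorithms.

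For decoding by linear programming, no hypothesis is needed. ML-decoding optimises a linear function over the \emph{codeword polytope} of $C$, the convex hull of $C$ in $\bR^n$; see [\ref{fwk05}]. The \emph{extension complexity} of a polytope is the least number of facets of a polytope that maps affinely onto it.

\begin{theorem}\label{lpintro}
Let $\delta \in (0,1)$. If $n$ is sufficiently large, then the codeword polytope of every $\delta$-good binary linear code of length $n$ has extension complexity at least $n^{(\log n)/1100}$.
\end{theorem}

These are worst-case statements about all received words. They do not conflict with the fast algorithms that correct a small constant fraction of errors [\ref{ss96}]. Nor do they restrict thresholds, since direct sums of suitable codes of length $O(\log n)$ approach capacity and can be decoded by exhaustive search. What they do restrict is the error exponent. On a binary symmetric channel with bit-error rate $p$, a code of distance $d$ has ML-decoding error probability at least $p^d$. A family of positive rate with exponentially small error probability is therefore asymptotically good, and both theorems apply to it.

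\subsection*{Minor-Closed Classes}
A \emph{minor} of a code is a code obtained from it by puncturing, shortening and renaming coordinates. Geelen, Gerards and Whittle [\ref{ggw}] conjectured that an asymptotically good minor-closed class of binary linear codes contains every binary linear code. Nelson and van Zwam [\ref{nvz15}] deduced this from the structure theorem announced in [\ref{ggw}]. Our lower bounds rest on the following quantitative statement, whose proof uses no structure theory.

\begin{theorem}\label{minorintro}
Let $\delta \in (0,1)$. If $n$ is sufficiently large and $C$ is a $\delta$-good binary linear code of length $n$, then every binary linear code of length at most $n^{1/20}$ and dimension at most $(\log n)^2/600$ is a minor of $C$.
\end{theorem}

The size of the dimension is the essential point. A minor of dimension $O(\log n)$ can be decoded in time polynomial in $n$ by listing its codewords, so such minors give no superpolynomial bound.

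Theorem~\ref{minorintro} is a special case of Theorem~\ref{maintechnical}, which finds the minor in a robust form. The proof has two stages. In Section~\ref{biassection} we show that the columns of a parity-check matrix of any good code yield, after restricting to a subspace and passing to a quotient, a distribution with polynomially small bias. In Section~\ref{embedsection} we use this distribution to impose prescribed linear dependencies one at a time. Each dependency consumes only a fraction $O(1/\log n)$ of the remaining dimension, which is why $\Omega((\log n)^2)$ of them are available.

Erasing a coordinate has the same effect as puncturing it. We therefore also obtain a statement about the binary symmetric channel with no erasures.

\begin{corollary}\label{bscintro}
Assume Hypothesis~\ref{eth}. Let $\cC$ be a class of binary linear codes that is closed under puncturing. If some polynomial-time algorithm, given a generator matrix of a code in $\cC$ and a binary word, finds a nearest codeword, then $\cC$ is not asymptotically good.
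\end{corollary}

We do not know whether erasures can be dispensed with in Theorem~\ref{mainintro} itself, or whether its bound can be raised to $2^{n^{\Omega(1)}}$. We expect that linear distance is more than is needed.

\begin{conjecture}
For all $\eps > 0$ there exists $c > 0$ such that, if $n$ is sufficiently large, then every binary linear code of length $n$, rate at least $\eps$ and distance at least $n^{\eps}$ has as a minor each binary linear code of length at most $n^c$ and dimension at most $c(\log n)^2$.
\end{conjecture}

\section{Preliminaries}

All codes and vector spaces are over $\GF(2)$. For a word $c \in \GF(2)^E$ and a set $X \subseteq E$, we write $c|X$ for the restriction of $c$ to $X$, and $\wt(c)$ for the weight of $c$. If $C \subseteq \GF(2)^E$ is a code and $(X,K,Y)$ is a partition of $E$, then puncturing $K$ and shortening $Y$ gives the minor
\[\{c|X \colon c \in C,\ c|Y = 0\}.\]
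Throughout, $\delta$ is fixed and $n$ tends to infinity. Implied constants, and the meaning of `sufficiently large', may depend on $\delta$ but not on the code.

\subsection{Bias}
Let $\mu$ be a probability distribution on a finite vector space $W$ with dual space $W^*$. For $y \in W^*$, let
\[\hmu(y) = \ev_{x \sim \mu}(-1)^{y(x)},\]
so that $y(x) = 0$ with probability $\tfrac12(1+\hmu(y))$. For a subspace $H$ of $W^*$, let $H^\perp$ denote the subspace of $W$ on which all members of $H$ vanish. Orthogonality of characters gives
\begin{equation}\label{mass}
\mu(H^\perp) = \frac{1}{|H|}\sum_{y \in H}\hmu(y).
\end{equation}
Similarly, if $Z_j$ is the sum of $j$ independent samples from $\mu$, then for each $z \in W$ we have
\begin{equation}\label{inversion}
\prob(Z_j \in z + H^\perp) = \frac{1}{|H|}\sum_{y \in H}(-1)^{y(z)}\hmu(y)^j.
\end{equation}
Following Naor and Naor [\ref{nn93}], we call $\mu$ \emph{$\lambda$-biased} if $|\hmu(y)| \le \lambda$ for every nonzero $y \in W^*$. Separating the term $y = 0$ in (\ref{inversion}) gives a standard estimate.

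\begin{lemma}\label{mixing}
If $\mu$ is $\lambda$-biased and $A$ is a subspace of $W$ of codimension $\rho$, then $|\prob(Z_j \in z + A) - 2^{-\rho}| \le \lambda^j$ for all $z \in W$ and $j \ge 1$.
\end{lemma}

We need one result from additive combinatorics. It is obtained by applying the Balog--Szemer\'edi theorem [\ref{bs94}], which gives a large subset of $S$ with bounded doubling, and then Ruzsa's theorem [\ref{ruzsa}], which bounds the span of that subset. Both can be found in [\ref{tv}].

\begin{theorem}\label{bsr}
For each $\xi > 0$ there exists $\kappa > 0$ with the following property. Let $S$ be a nonempty subset of a finite vector space $U$ over $\GF(2)$, and suppose that $y + y' \in S$ for at least $\xi|S|^2$ pairs $(y,y') \in S^2$. Then $U$ has a subspace $H$ with $|S \cap H| \ge \kappa\max(|S|,|H|)$.
\end{theorem}

\subsection{Slices}
Let $C \subseteq \GF(2)^E$ be a code, let $W_C = \GF(2)^E/C$, and for $e \in E$ let $h_e \in W_C$ be the image of the unit vector at $e$. These vectors are the columns of a parity-check matrix of $C$. For $J \subseteq E$ we write $h(J) = \sum_{e \in J}h_e$, so $h(J) = 0$ exactly when $J$ is the support of a codeword. For $K \subseteq E$, let $W_C/K$ denote the quotient of $W_C$ by the span of $\{h_e \colon e \in K\}$.

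A \emph{slice} of $C$ is a pair $(K,P)$ of subsets of $E$, not necessarily disjoint, with $P \ne \varnothing$. Its \emph{space} is the subspace $W$ of $W_C/K$ spanned by the images of the vectors $h_e$ with $e \in P$, and its \emph{dimension} is $\dim W$. Its \emph{distribution} $\mu$ is the law of the image of $h_e$ for a uniformly random $e \in P$.

To \emph{contract} a set $Q \subseteq P$ is to replace $(K,P)$ by $(K \cup Q,P)$. This replaces $W^*$ by the subspace of functionals that vanish on the images of the elements of $Q$; we say that these functionals \emph{survive}. The value $\hmu(y)$ of each survivor $y$ is unchanged, and the dimension falls by at most $|Q|$.

\subsection{Complexity}
We use the exponential time hypothesis of Impagliazzo, Paturi and Zane [\ref{ipz}] in its form for circuits. As their sparsification lemma permits, we measure formulas by their number of clauses.

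\begin{hypothesis}\label{eth}
There exists $\gamma > 0$ such that, for all sufficiently large $v$, every Boolean circuit that decides the satisfiability of $3$-CNF formulas with at most $v$ clauses has size at least $2^{\gamma v}$.
\end{hypothesis}

We also use H{\aa}stad's theorem on linear equations [\ref{hastad}], with the almost-linear reduction of Moshkovitz and Raz [\ref{mr10}].

\begin{theorem}\label{pcp}
For each $\eps > 0$ there is a polynomial-time algorithm that converts a $3$-CNF formula with at most $v$ clauses into a list of $M \le v^{1+o(1)}$ linear equations over $\GF(2)$, each in at most three variables, so that
\begin{itemize}
\item if the formula is satisfiable, then some assignment violates at most $\eps M$ equations, and
\item otherwise, every assignment violates at least $M/3$ equations.
\end{itemize}
\end{theorem}

\section{Small bias}\label{biassection}

The aim of this section is to show that every good code has a slice of polynomially large dimension and polynomially small bias. We fix the notation
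\[r = \lfloor n^{1/4}\rfloor, \qquad \lambda = n^{-1/8}, \qquad \beta = \delta/100.\]

We begin with a slice in which no subspace is too popular and an exponentially small proportion of functionals are biased. The first step is to discard random rows of a parity-check matrix in standard form. It is related to the use of Haussler's packing lemma by Davies, Hatzel, Knauer, McCarty and Ueckerdt [\ref{dhkmu}].

\begin{lemma}\label{spread}
If $n$ is sufficiently large, then every $\delta$-good code $C$ of length $n$ has a slice of dimension at most $r$ whose space $W$ and distribution $\mu$ satisfy the following.
\begin{enumerate}[(a)]
\item\label{light} $\mu(H^\perp) \le n^{-\dim H/(5r)}$ for every subspace $H$ of $W^*$.
\item\label{few} At most $2^{-4\beta r}|W^*|$ functionals $y \in W^*$ have $|\hmu(y)| > \lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B \subseteq E$ index a basis of $W_C$, and let $I = E \setminus B$. Then $|I| = \dim C \ge \delta n$. Let $g$ be the largest even integer with $g\log n \le \delta r/2$. For large $n$ we have $g \le r$ and $g \log n \ge \delta r/3$.

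\begin{claim}\label{girth}
There is a set $K \subseteq B$ such that $W_C/K$ has dimension $r$, and $h(J)$ has nonzero image in $W_C/K$ whenever $J \subseteq I$ and $1 \le |J| \le g$.
\end{claim}
\begin{proof}[Proof of claim:]
For each such $J$ there is a unique $B_J \subseteq B$ with $h(J) = h(B_J)$. The set $J \cup B_J$ is the support of a nonzero codeword, so $|B_J| \ge \delta n - g \ge \delta n/2$. In particular $|B| \ge r$. A uniformly random $r$-element subset of $B$ misses $B_J$ with probability at most $(1-\delta/2)^r < 2^{-\delta r/2}$, and there are at most $n^g \le 2^{\delta r/2}$ sets $J$. Hence some $r$-element set $B' \subseteq B$ meets every $B_J$, and $K = B \setminus B'$ is as required.
\end{proof}

For a subspace $F$ of $W_C/K$, let $P(F)$ be the set of $e \in I$ for which the image of $h_e$ lies in $F$. Choose a subspace $W$ that maximises
\[|P(W)|\, n^{-\dim W/(5r)},\]
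and let $P = P(W)$. Comparison with the whole space gives $|P| \ge |I|n^{-1/5} \ge n^{3/4}$. By maximality, $W$ is spanned by the images of the elements of $P$, so it is the space of the slice $(K,P)$. Comparison with the subspace $H^\perp$ of $W$ gives (\ref{light}).

By Claim~\ref{girth}, a sequence of $g$ elements of $P$ has sum zero in $W$ only if each element occurs in it an even number of times. The positions of such a sequence can be split into pairs with equal entries, so there are at most $g^{g/2}|P|^{g/2}$ such sequences. Now (\ref{inversion}) gives
\[\frac{1}{|W^*|}\sum_{y \in W^*}\hmu(y)^g = \prob(Z_g = 0) \le \left(\frac{g}{|P|}\right)^{g/2} \le n^{-g/4}.\]
As $g$ is even, the proportion of $y$ with $|\hmu(y)| > \lambda$ is at most
\[\lambda^{-g}n^{-g/4} = n^{-g/8} \le 2^{-\delta r/24} \le 2^{-4\beta r},\]
which is (\ref{few}).
\end{proof}

By (\ref{few}), a uniformly random subspace of $W^*$ of dimension about $\beta r$ would contain no nonzero functional with $|\hmu(y)| > \lambda$. But we may only pass to subspaces given by contraction, and a functional with large positive bias is unusually likely to survive a random contraction. We first eliminate the functionals of intermediate bias. This leaves a gap in the values of $\hmu$, which forces the remaining biased functionals to resemble a subspace; property (\ref{light}) then shows that they are few. The use of Theorem~\ref{bsr} on a set of large Fourier coefficients is familiar in additive combinatorics; see [\ref{tv}, Section~4.6] and [\ref{blr}].

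\begin{lemma}\label{smallbias}
If $n$ is sufficiently large, then every $\delta$-good code of length $n$ has a slice of dimension $\lfloor n^{1/10}\rfloor$ whose distribution is $\lambda$-biased.
\end{lemma}
\begin{proof}
Let $(K,P)$ be given by Lemma~\ref{spread}, with space $W$ and distribution $\mu$, and let $\rho = \dim W \le r$. Since $\hmu(0) = 1$, property (\ref{few}) implies that $\rho \ge 4\beta r$.

\begin{claim}
Some subset of $P$ can be contracted so that the space $U$ of survivors has dimension at least $\beta r$, and each $y \in U$ satisfies either $|\hmu(y)| \le \lambda$ or $\hmu(y) \ge \beta$.
\end{claim}
\begin{proof}[Proof of claim:]
Contract $j = \rho - \lceil \beta r\rceil$ independent uniformly random elements of $P$. The space of survivors has dimension at least $\rho - j \ge \beta r$. A functional $y$ with $\hmu(y) < \beta$ survives with probability at most $2^{-j}(1+\beta)^j \le 2^{-j+2\beta r}$. By (\ref{few}), the expected number of survivors with $|\hmu(y)| > \lambda$ and $\hmu(y) < \beta$ is therefore at most
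\[2^{\rho - 4\beta r}\cdot 2^{-j+2\beta r} \le 2^{1-\beta r} < 1.\]
So in some outcome there are none.
\end{proof}

Make this contraction. From now on $U$ is the dual space of our slice. Let $S = \{y \in U\colon \hmu(y) \ge \beta\}$, and note that $0 \in S$.

\begin{claim}\label{smallS}
$\log|S| = O(r/\log n)$.
\end{claim}
\begin{proof}[Proof of claim:]
By the Cauchy--Schwarz inequality,
\begin{align*}
\frac{1}{|S|^2}\sum_{y,y' \in S}\hmu(y+y') &= \ev_{x \sim \mu}\Bigg[\bigg(\frac{1}{|S|}\sum_{y \in S}(-1)^{y(x)}\bigg)^2\Bigg]\\
&\ge \bigg(\frac{1}{|S|}\sum_{y \in S}\hmu(y)\bigg)^2 \ge \beta^2.
\end{align*}
Each term $\hmu(y+y')$ is at most $1$, and is at most $\lambda$ unless $y + y' \in S$. So the proportion of pairs with $y + y' \in S$ is at least $\beta^2 - \lambda \ge \beta^2/2$. Theorem~\ref{bsr} gives a subspace $H$ of $U$ with $|S \cap H| \ge \kappa\max(|S|,|H|)$, where $\kappa > 0$ depends only on $\delta$. Viewing $H$ as a subspace of $W^*$, we obtain from (\ref{light}) and (\ref{mass}) that
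\[n^{-\dim H/(5r)} \ge \mu(H^\perp) \ge \kappa\beta - \lambda \ge \tfrac12\kappa\beta.\]
Hence $\dim H \le 5r\log\big(\tfrac{2}{\kappa\beta}\big)/\log n$, and the claim follows from $|S| \le |H|/\kappa$.
\end{proof}

\begin{claim}
A further $O(r/\log n)$ elements of $P$ can be contracted so that no nonzero member of $S$ survives.
\end{claim}
\begin{proof}[Proof of claim:]
Let $S_0 = \{y \in U\colon \hmu(y) \ge 1 - \beta/2\}$. If $y \in S_0$ and $y' \in S$, then
\[|\hmu(y+y') - \hmu(y')| \le 2\prob_{x \sim \mu}(y(x) = 1) = 1 - \hmu(y) \le \beta/2.\]
Thus $\hmu(y+y') \ge \beta/2 > \lambda$, and so $y + y' \in S$. It follows by induction that the span $U_0$ of $S_0$ is contained in $S$, whence $\dim U_0 \le \log|S|$. The images of the elements of $P$ span $W$, so each nonzero functional is nonzero on one of them. We can therefore contract at most $\dim U_0$ elements so that no nonzero member of $U_0$ survives.

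Each $y \in S \setminus S_0$ is nonzero on a random element of $P$ with probability at least $\beta/4$. If we contract $q = \lceil 4\beta^{-1}\log|S|\rceil + 1$ independent random elements, then the expected number of survivors in $S \setminus S_0$ is at most $|S|e^{-\beta q/4} < 1$. Hence some choice leaves none. By Claim~\ref{smallS}, we have contracted $O(r/\log n)$ elements in all.
\end{proof}

The resulting slice has a $\lambda$-biased distribution, and its dimension is at least $\beta r - O(r/\log n) \ge n^{1/10}$. Contracting an element of $P$ with nonzero image lowers the dimension by exactly one and keeps the distribution $\lambda$-biased, so we may lower the dimension to $\lfloor n^{1/10}\rfloor$.
\end{proof}

\section{Embeddings}\label{embedsection}

We can now state and prove the technical form of Theorem~\ref{minorintro}. Its second conclusion says that a codeword with few nonzero entries on the shortened coordinates is close to a word of the minor. This will let us replace shortening by the finite penalties that a received word can impose.

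\begin{theorem}\label{maintechnical}
Let $\delta \in (0,1)$, let $n$ be sufficiently large, and let $C \subseteq \GF(2)^E$ be a $\delta$-good code of length $n$. Let $D$ be a code of length $m \le n^{1/20}$ and dimension $t \le (\log n)^2/600$. Then there are a partition $(X,K,Y)$ of $E$ and an identification of $X$ with the coordinates of $D$ such that
\begin{enumerate}[(i)]
\item\label{complete} each word of $D$ equals $c|X$ for some $c \in C$ with $c|Y = 0$, and
\item\label{sound} $\dist(c|X,D) \le 50\wt(c|Y)$ for every $c \in C$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\lambda = n^{-1/8}$ and $s = \lfloor n^{1/10}\rfloor$. Let $(K_0,P)$ be the slice given by Lemma~\ref{smallbias}, and let $W$ be its space. We write $\bar h_e$ and $\bar h(J)$ for the images of $h_e$ and $h(J)$ in $W_C/K_0$. These are defined for all $e \in E$ and $J \subseteq E$, although they need not lie in $W$.

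Set $\rho_0 = s$ and, for $1 \le i \le t$, set
\[\ell_i = \left\lceil \frac{8(\rho_{i-1}+1)}{\log n}\right\rceil, \qquad \rho_i = \rho_{i-1} - 2\ell_i.\]
This choice ensures that
\begin{equation}\label{elli}
\lambda^{\ell_i} \le \tfrac12 \cdot 2^{-\rho_{i-1}}.
\end{equation}

\begin{claim}\label{room}
$\rho_i \ge n^{1/18}$ for $0 \le i \le t$.
\end{claim}
\begin{proof}[Proof of claim:]
Suppose that this holds for all indices less than $i$. Then $2\ell_j \le 17\rho_{j-1}/\log n$ for $1 \le j \le i$. Since $17 < 25\ln 2$, for large $n$ we have
\[\rho_i \ge s\left(1 - \frac{17}{\log n}\right)^{t} \ge s\,2^{-25t/\log n} \ge s\,n^{-1/24} \ge n^{1/18}. \qedhere\]
\end{proof}

Let $T_0$ be the set of coordinates of $D$, and let $D_1,\dotsc,D_t \subseteq T_0$ be the supports of the words in a basis of $D$. Take further disjoint sets $T_1,\dotsc,T_t$ with $|T_i| = 2\ell_i$, and let $\Omega = T_0 \cup \dotsb \cup T_t$. Then
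\[|\Omega| = m + s - \rho_t \le s.\]

We construct a random map $\phi\colon \Omega \to P$, writing $u(I) = \sum_{a \in I}\bar h_{\phi(a)}$ for $I \subseteq \Omega$. On $T_0$, the values of $\phi$ are independent and uniform. Suppose that $\phi$ has been chosen on $T_0 \cup \dotsb \cup T_{i-1}$. As $|T_1 \cup \dotsb \cup T_{i-1}| = s - \rho_{i-1}$, we can choose, by some fixed rule, a subspace $A_{i-1}$ of $W$ of codimension exactly $\rho_{i-1}$ that contains $\bar h_{\phi(a)}$ for all $a \in T_1 \cup \dotsb \cup T_{i-1}$. We then choose $\phi|T_i$ uniformly from the maps $T_i \to P$ that satisfy
\begin{equation}\label{relation}
u(T_i) \in u(D_i) + A_{i-1}.
\end{equation}
By Lemma~\ref{mixing} and (\ref{elli}), these make up a proportion at least $\tfrac12 \cdot 2^{-\rho_{i-1}}$ of all maps $T_i \to P$, so the construction is well defined.

Call a set $I \subseteq \Omega$ \emph{reduced} if $|I \cap T_i| \le \ell_i$ for $1 \le i \le t$. The conditioning in (\ref{relation}) has little effect on such sets.

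\begin{claim}\label{pointmass}
If $I$ is nonempty and reduced, and $z \in W_C/K_0$, then
\[\prob(u(I) = z) \le 3^t2^{-s} + (3\lambda)^{|I|}.\]
\end{claim}
\begin{proof}[Proof of claim:]
Fix $i \ge 1$, condition on the values of $\phi$ on $T_0 \cup \dotsb \cup T_{i-1}$, and fix a map $f\colon I \cap T_i \to P$. At least $\ell_i$ elements of $T_i$ lie outside $I$. So by Lemma~\ref{mixing} and (\ref{elli}), a uniformly random extension of $f$ to $T_i$ satisfies (\ref{relation}) with probability at most $\tfrac32 \cdot 2^{-\rho_{i-1}}$. The conditional probability that $\phi$ extends $f$ is therefore at most $3|P|^{-|I \cap T_i|}$.

Multiply these bounds over those $i \ge 1$ for which $T_i$ meets $I$. We find that $\phi|I$ takes each value with probability at most $3^{\min(t,|I|)}|P|^{-|I|}$. For $z \in W$, Lemma~\ref{mixing} with $A = \{0\}$ now gives
\[\prob(u(I) = z) \le 3^{\min(t,|I|)}\big(2^{-s} + \lambda^{|I|}\big).\]
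For $z \notin W$ the probability is zero.
\end{proof}

\begin{claim}\label{generic}
There is an outcome $\phi$ with the following property: if $I \subseteq \Omega$ is reduced, $J \subseteq E$ has size at most $m$, and $u(I) = \bar h(J)$, then $|I| \le 50|J|$.
\end{claim}
\begin{proof}[Proof of claim:]
There are at most $n^j$ sets $J$ of size $j$, and at most $s^a$ sets $I$ of size $a$. By Claim~\ref{pointmass}, the property fails with probability at most
\[\sum_{j=0}^m n^j\,2^{|\Omega|}\,3^t\,2^{-s} + \sum_{j=0}^m n^j\sum_{a > 50j}(3s\lambda)^a.\]
The first sum is at most $(m+1)(2n)^m3^t2^{-\rho_t}$. This tends to zero, because $m \le n^{1/20}$ while $\rho_t \ge n^{1/18}$. Since $3s\lambda \le 3n^{-1/40} \le \tfrac12$, the second sum is at most
\[\sum_{j \ge 0}2n^j\big(3n^{-1/40}\big)^{50j+1} = 6n^{-1/40}\sum_{j \ge 0}\big(3^{50}n^{-1/4}\big)^j,\]
which also tends to zero.
\end{proof}

Fix such a map $\phi$. Taking $J = \varnothing$ shows that
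\begin{equation}\label{nozero}
u(I) \ne 0 \quad\text{for every nonempty reduced set $I$.}
\end{equation}
Each $\ell_i$ is at least $2$, so all sets of size one or two are reduced. Hence $\phi$ is injective and its image is disjoint from $K_0$. We add sets by symmetric difference, so that $u$ is additive.

\begin{claim}\label{relations}
For $1 \le i \le t$ there is a set $R_i$ with $u(R_i) = 0$ and
\[D_i \cup T_i \subseteq R_i \subseteq D_i \cup T_1 \cup \dotsb \cup T_i.\]
Moreover, for $0 \le i \le t$, every subset of $T_0 \cup \dotsb \cup T_i$ can be made reduced by adding to it some of the sets $R_1,\dotsc,R_i$.
\end{claim}
\begin{proof}[Proof of claim:]
The second statement holds as soon as $R_1,\dotsc,R_i$ exist. Indeed, for $j = i,i-1,\dotsc,1$ in turn, add $R_j$ if the current set contains more than half of $T_j$. This complements the set within $T_j$, and does not change it within any later $T_{j'}$.

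Now suppose that $R_1,\dotsc,R_{i-1}$ exist, and let $I \subseteq T_1 \cup \dotsb \cup T_{i-1}$ satisfy $u(I) = 0$. Making $I$ reduced and applying (\ref{nozero}), we see that $I$ is a sum of some of $R_1,\dotsc,R_{i-1}$. The corresponding sets $D_j$ add up to $I \cap T_0 = \varnothing$. They come from a basis of $D$, so the sum has no terms and $I = \varnothing$. Thus the $s - \rho_{i-1}$ vectors $\bar h_{\phi(a)}$ with $a \in T_1 \cup \dotsb \cup T_{i-1}$ are linearly independent, and so they span $A_{i-1}$. The existence of $R_i$ now follows from (\ref{relation}).
\end{proof}

Let $X = \phi(T_0)$, identified with $T_0$ by $\phi$. Let $K = K_0 \cup \phi(\Omega \setminus T_0)$ and $Y = E \setminus (X \cup K)$. Since $\bar h(\phi(R_i)) = 0$, the union of $\phi(R_i)$ with some subset of $K_0$ is the support of a codeword of $C$. This support avoids $Y$ and meets $X$ in $D_i$. Conclusion (\ref{complete}) follows by linearity.

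For (\ref{sound}), let $c \in C$, let $J$ be the support of $c|Y$, and let $I = \{a \in \Omega\colon c_{\phi(a)} = 1\}$. As $\dist(c|X,D) \le m$, we may assume that $|J| \le m$. Since $c$ is a codeword and $\bar h_e = 0$ for $e \in K_0$, we have $u(I) = \bar h(J)$. By Claim~\ref{relations}, adding some of the sets $R_i$ to $I$ gives a reduced set $I'$ with $u(I') = \bar h(J)$. Claim~\ref{generic} gives $|I'| \le 50|J|$. The set $I' \cap T_0$ is the support of the sum of $c|X$ and a word of $D$, so $\dist(c|X,D) \le 50|J|$.
\end{proof}

Conclusions (\ref{complete}) and (\ref{sound}) together imply that $D = \{c|X\colon c \in C,\ c|Y = 0\}$. This proves Theorem~\ref{minorintro}.

\section{The Lower Bounds}

It remains to apply Theorem~\ref{maintechnical} to suitable codes $D$. In each case $D$ depends only on $n$. The partition $(X,K,Y)$ can therefore be built into a circuit, and we never need to compute it. We start with Theorem~\ref{mainintro}, which we restate.

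\begin{theorem}\label{mainrev}
Assume Hypothesis~\ref{eth}, and let $\delta,\eta \in (0,1)$ and $\alpha \ge 1$. If $n$ is sufficiently large, then every $\alpha$-decoder for every $\delta$-good code of length $n$ has size at least $2^{(\log n)^{2-\eta}}$.
\end{theorem}
\begin{proof}
Suppose that the $\delta$-good code $C$ of length $n$ has an $\alpha$-decoder of size $\sigma$. Let
\[t = \lfloor (\log n)^2/600\rfloor, \qquad v = \lfloor (\log n)^{2-\eta/2}\rfloor, \qquad \eps = \tfrac{1}{200\alpha}.\]
Let $D$ be the code that encodes $x \in \GF(2)^t$ by listing, $t$ times each, the values of all linear forms involving at most three of $x_1,\dotsc,x_t$. It has dimension $t$ and length at most $t^4$. Let $(X,K,Y)$ be given by Theorem~\ref{maintechnical} for $C$ and $D$.

Given a $3$-CNF formula with at most $v$ clauses, apply Theorem~\ref{pcp}. For large $n$ this produces $M \le t/3$ equations, and we may take their variables to be among $x_1,\dotsc,x_t$. Define a received word $z$ as follows. For each equation, choose a new coordinate in $X$ that carries its left-hand side, and let $z$ equal its right-hand side there. Erase the rest of $X$ and all of $K$, and let $z$ be zero on $Y$.

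Let $\omega$ be the least number of equations violated by an assignment, so that $\omega = \dist(z|X,D)$. By (\ref{complete}) we have $\dist(z,C) \le \omega$. By (\ref{sound}), every $c \in C$ satisfies
\[\omega \le \dist(z|X,c|X) + 50\wt(c|Y) \le 50\dist(z,c).\]
Let $c$ be the output of the decoder on $z$. If the formula is satisfiable, then $\dist(z,c) \le \alpha\eps M = M/200$. If it is not, then $\dist(z,c) \ge \omega/50 \ge M/150$.

The word $z$ is constant outside $X$, and $z|X$ is computed from the formula by a circuit of size polynomial in $\log n$. Computing $\dist(z,c)$ and comparing it with $M/200$ takes $O(n\log n)$ further gates. So satisfiability is decided by a circuit of size at most $\sigma + n^2$. Hypothesis~\ref{eth} gives $\sigma \ge 2^{\gamma v} - n^2$, which exceeds $2^{(\log n)^{2-\eta}}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bscintro}]
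Let $C \in \cC$ have length $n$, and let $z \in \{0,1,*\}^n$. Delete the erased columns from a generator matrix of $C$, apply the algorithm to the punctured code, and extend its answer to a word of $C$ by solving a linear system. This takes polynomial time, so $C$ has a $1$-decoder of size polynomial in $n$. By Theorem~\ref{mainrev}, for each $\delta$ the $\delta$-good codes in $\cC$ have bounded length.
\end{proof}

When the decoder is given reliabilities, there is a direct reduction that avoids Theorem~\ref{pcp}. A \emph{soft-decision decoder} for a code $C \subseteq \GF(2)^E$ of length $n$ is a circuit that, given integers $w_e \in [-n,n]$ for $e \in E$, returns a word $c \in C$ maximising $\sum_{e}w_e(-1)^{c_e}$. The next result shows that polynomial-size decoders of this kind for good codes would find cliques of logarithmic size with polynomial-size circuits.

\begin{theorem}
Let $\delta \in (0,1)$, let $n$ be sufficiently large, and let $b = \lfloor (\log n)/50\rfloor$. If some $\delta$-good code of length $n$ has a soft-decision decoder of size $\sigma$, then a circuit of size $\sigma + n^{O(1)}$ decides whether a graph on $2^b$ vertices has a clique on $b$ vertices.
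\end{theorem}
\begin{proof}
Write $x \in \GF(2)^{b^2}$ as $(x_1,\dotsc,x_b)$, where each $x_i \in \GF(2)^b$. Let $D$ encode $x$ by listing $y(x)$ for every linear form $y$ that depends on at most two of the blocks $x_i$. This code has dimension $b^2 \le (\log n)^2/600$ and length at most $b^24^b \le n^{1/20}$. Let $(X,K,Y)$ be given by Theorem~\ref{maintechnical}.

Given a simple graph with vertex set $\GF(2)^b$, let $f(x)$ count the pairs $i < j$ for which $x_i$ and $x_j$ are adjacent. The graph has a clique on $b$ vertices if and only if $\max f = \binom b2$. Taking the Fourier expansion of the contribution of each pair gives
\[4^bf(x) = \sum_{y \in X}a_y(-1)^{y(x)},\]
where the $a_y$ are integers, computable in time polynomial in $n$, with $\sum_y|a_y| \le b^216^b < n$. Use the weights $a_y$ on $X$, zero on $K$, and $n$ on $Y$. A codeword that is nonzero on $Y$ then scores less than the zero word. So the decoder returns a word $c$ with $c|Y = 0$, and $c|X$ is the encoding of a maximiser of $f$.
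\end{proof}

We finish with the unconditional bound for linear programs.

\begin{proof}[Proof of Theorem~\ref{lpintro}]
Let $t = \lfloor (\log n)^2/600\rfloor$ and let $D$ be the cocycle code of the complete graph $K_{t+1}$, which has dimension $t$ and length $\binom{t+1}{2}$. Its codeword polytope is the cut polytope of $K_{t+1}$. Fiorini, Massar, Pokutta, Tiwary and de Wolf [\ref{fmptw}] showed that this polytope has exponential extension complexity. More precisely, it is linearly isomorphic to the correlation polytope on $t$ variables (see [\ref{fmptw}]), whose extension complexity is at least $(3/2)^t$ by a theorem of Kaibel and Weltge [\ref{kw15}].

Let $C$ be a $\delta$-good code of length $n$, and let $(X,K,Y)$ be given by Theorem~\ref{maintechnical} for $C$ and $D$. The points of the codeword polytope of $C$ that vanish on $Y$ form a face, and the projection of this face onto the coordinates in $X$ is the codeword polytope of $D$. Taking faces and projections does not increase extension complexity. The codeword polytope of $C$ therefore has extension complexity at least $(3/2)^t \ge n^{(\log n)/1100}$.
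\end{proof}

\section*{References}

\newcounter{refs}

\begin{list}{[\arabic{refs}]}
{\usecounter{refs}\setlength{\leftmargin}{10mm}\setlength{\itemsep}{0mm}}

\item\label{bs94}
A. Balog and E. Szemer\'edi,
A statistical theorem of set addition,
Combinatorica 14 (1994), 263--268.

\item\label{blr}
E. Ben-Sasson, S. Lovett and N. Ron-Zewi,
An additive combinatorics approach relating rank to communication complexity,
J. ACM 61 (2014), Article 22.

\item\label{bmt78}
E.R. Berlekamp, R.J. McEliece and H.C.A. van Tilborg,
On the inherent intractability of certain coding problems,
IEEE Trans. Inform. Theory 24 (1978), 384--386.

\item\label{bn90}
J. Bruck and M. Naor,
The hardness of decoding linear codes with preprocessing,
IEEE Trans. Inform. Theory 36 (1990), 381--385.

\item\label{dhkmu}
J. Davies, M. Hatzel, K. Knauer, R. McCarty and T. Ueckerdt,
Girth in $\GF(q)$-representable matroids,
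arXiv:2504.21797.

\item\label{etv99}
T. Etzion, A. Trachtenberg and A. Vardy,
Which codes have cycle-free Tanner graphs?,
IEEE Trans. Inform. Theory 45 (1999), 2173--2181.

\item\label{fm04}
U. Feige and D. Micciancio,
The inapproximability of lattice and coding problems with preprocessing,
J. Comput. System Sci. 69 (2004), 45--67.

\item\label{fwk05}
J. Feldman, M.J. Wainwright and D.R. Karger,
Using linear programming to decode binary linear codes,
IEEE Trans. Inform. Theory 51 (2005), 954--972.

\item\label{fmptw}
S. Fiorini, S. Massar, S. Pokutta, H.R. Tiwary and R. de Wolf,
Exponential lower bounds for polytopes in combinatorial optimization,
J. ACM 62 (2015), Article 17.

\item\label{ggw}
J. Geelen, B. Gerards and G. Whittle,
The highly connected matroids in minor-closed classes,
Ann. Comb. 19 (2015), 107--123.

\item\label{gv05}
V. Guruswami and A. Vardy,
Maximum-likelihood decoding of Reed--Solomon codes is NP-hard,
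IEEE Trans. Inform. Theory 51 (2005), 2249--2256.

\item\label{hastad}
J. H{\aa}stad,
Some optimal inapproximability results,
J. ACM 48 (2001), 798--859.

\item\label{ipz}
R. Impagliazzo, R. Paturi and F. Zane,
Which problems have strongly exponential complexity?,
J. Comput. System Sci. 63 (2001), 512--530.

\item\label{kw15}
V. Kaibel and S. Weltge,
A short proof that the extension complexity of the correlation polytope grows exponentially,
Discrete Comput. Geom. 53 (2015), 397--401.

\item\label{kashyap}
N. Kashyap,
A decomposition theory for binary linear codes,
IEEE Trans. Inform. Theory 54 (2008), 3035--3058.

\item\label{lv95}
A. Lafourcade and A. Vardy,
Asymptotically good codes have infinite trellis complexity,
IEEE Trans. Inform. Theory 41 (1995), 555--559.

\item\label{mr10}
D. Moshkovitz and R. Raz,
Two-query PCP with subconstant error,
J. ACM 57 (2010), Article 29.

\item\label{nn93}
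J. Naor and M. Naor,
Small-bias probability spaces: efficient constructions and applications,
SIAM J. Comput. 22 (1993), 838--856.

\item\label{nvz15}
P. Nelson and S.H.M. van Zwam,
On the existence of asymptotically good linear codes in minor-closed classes,
IEEE Trans. Inform. Theory 61 (2015), 1153--1158.

\item\label{nvz16}
P. Nelson and S.H.M. van Zwam,
The maximum-likelihood decoding threshold for cycle codes of graphs,
arXiv:1504.05225.

\item\label{nh81}
S.C. Ntafos and S.L. Hakimi,
On the complexity of some coding problems,
IEEE Trans. Inform. Theory 27 (1981), 794--796.

\item\label{ruzsa}
I.Z. Ruzsa,
An analog of Freiman's theorem in groups,
Ast\'erisque 258 (1999), 323--326.

\item\label{ss96}
M. Sipser and D.A. Spielman,
Expander codes,
IEEE Trans. Inform. Theory 42 (1996), 1710--1722.

\item\label{tv}
T. Tao and V.H. Vu,
Additive Combinatorics,
Cambridge University Press, 2006.

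\end{list}

\end{document}
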